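\documentclass[reqno,11pt,a4paper]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[parfill]{parskip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\C{\mathbb{C}}
\def\cA{\mathcal{A}}
\def\hcA{\hat{\cA}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\d{\partial}
\def\vp{\varphi}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fd{\mathfrak{d}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fj{\mathfrak{j}}
\def\fk{\mathfrak{k}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fs{\mathfrak{s}}
\def\fsl{\mathfrak{sl}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Scalar Hamiltonian operators]{The Darboux theorem and the classification of scalar Hamiltonian operators}
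\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the analytic Hamiltonian differential operators of arbitrary order in a single dependent variable, near a generic point and up to contact transformations. They form four infinite series and finitely many exceptional families. The last exceptional operators have orders $15$ and $17$ and are associated with the root system $G_2$. We also prove the Darboux theorem in all orders: every such operator is the image of $\d_x$ under a differential substitution.
\end{abstract}
\maketitle

\section{Introduction}

We study local Poisson brackets in one dependent and one independent variable. In the perturbative approach to integrable PDEs such a bracket is a formal series in a dispersion parameter, with a leading term of hydrodynamic type. A single bracket of this kind has no invariants, since a formal Miura transformation reduces it to $\d_x$~\cite{g02,dms05,dz01}. The pencils are governed by the bi-Hamiltonian cohomology, which Carlet, Posthuma and Shadrin computed in the scalar case in~\cite{cps16}.

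The brackets of the KdV, Camassa--Holm and many other equations, however, are differential operators of finite order. Such an operator need not have a hydrodynamic limit, and a formal series is not an actual change of variables. In this setting the two basic questions about a single bracket are already difficult. The first is to list the Hamiltonian operators up to invertible changes of variables. The second, known as the Darboux problem, is whether each of them comes from $\d_x$ by a transformation of finite order, as the second KdV bracket does by the Miura map.

The classification problem goes back to Vinogradov and to Gelfand and Dorfman~\cite{gd79}. Both questions were answered in orders $1$ and $3$ in~\cite{av86,m87,o88}, and in order $5$ by Cooke~\cite{c91}. De Sole, Kac and Wakimoto~\cite{dkw10} continued the classification by computer up to order $13$, found infinite families, and proposed a conjectural classification in all orders. Vodov\'a~\cite{v11} found Darboux coordinates for one of these families. To our knowledge, neither question has been answered for arbitrary order.

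In this paper we answer both. Theorem~\ref{thm:darboux} states that every scalar Hamiltonian operator of order $2n+1$ is the image of $\d_x$ under a differential substitution of order $n$. Theorem~\ref{thm:main} gives the complete list of normal forms. In every order greater than $17$ it consists of the operators with field-independent coefficients and their reductions by the subalgebras of $\fsl_2$. In lower orders there are finitely many further families, and the bound $17$ is sharp.

We never solve the Jacobi identity directly. Instead, we attach to an operator of order $N$ a Lie algebra of dimension $N$ with an invariant scalar product, acting on a covering of the jet space. The bracket of this Lie algebra comes from the Gelfand--Dorfman bracket of one-forms~\cite{gd79}, and the covering generalizes Wilson's construction for KdV~\cite{w88}. We also borrow the reduction of quadratic Lie algebras by isotropic ideals from~\cite{mr85}, an argument on filiform Lie algebras from~\cite{v70}, and the use of screening fields from~\cite{ff96}.

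\subsection{Basic notions}

Everything is complex analytic and local. We denote by $J(x,u)$ a germ of the jet space with coordinates $x,u=u_0,u_1,\dots$, by $\cA$ the ring of holomorphic functions of finitely many of these coordinates, and by $\d=\d_x+\sum u_{s+1}\d_{u_s}$ the total derivative. All statements hold near a \emph{generic} point, that is, on an open dense set. In the proofs we move the base point off a proper analytic subset finitely many times, without further mention.

Let $H$ be a non-zero skew-adjoint differential operator with coefficients in $\cA$. Its order $N$ is odd. We call $H$ \emph{field-independent} if its coefficients depend only on $x$. We use the $\theta$-formalism~\cite{g02,lz13}. Let $\hcA=\cA[\theta=\theta_0,\theta_1,\dots]$ with odd variables $\theta_s=\d^s\theta$, and put
\[
P=\frac12\int\theta H\theta,\qquad D_P=\sum_{s\geq0}\d^s(H\theta)\,\d_{u_s}+\d^s\Big(\frac{\delta P}{\delta u}\Big)\d_{\theta_s}.
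\]
The operator $H$ is \emph{Hamiltonian} if its bracket satisfies the Jacobi identity, that is, if $D_P(\theta H\theta)\in\d\hcA$. In this case $D_P^2=0$.

A \emph{differential substitution} $J(y,w)\to J(x,u)$ is given by two independent functions $x=X$, $u=U$ on $J(y,w)$. Write $\ell_F=\sum F_{w_s}\d^s$ for the linearization of a function $F$. The \emph{order} of the substitution is the order of $L=\ell_U-(\d U/\d X)\ell_X$. The substitution \emph{takes} an operator $K$ to $H$ if
\begin{equation}\label{eq:law}
H=L\circ K\circ L^*\circ(\d X).
\end{equation}
If $K$ is Hamiltonian, then so is $H$, see~\cite{m87,o88}. The substitutions of order zero are the contact transformations, and operators related by them are called \emph{equivalent}.

A \emph{symmetry} of $K$ is a contact vector field that preserves it. In terms of its characteristic $Q(y,w,w_1)$ and of $D_Q=\sum(\d^sQ)\d_{w_s}$, the condition is
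\begin{equation}\label{eq:sym}
D_Q(K)=\ell_QK+K\ell_Q^*.
\end{equation}
Let $\fa$ be a finite-dimensional Lie algebra of symmetries. By Lie's theorem on differential invariants~\cite{o95}, its invariants are the functions of two of them, $x$ and $u$, and of the derivatives of $u$ with respect to $x$. This substitution has order $\dim\fa$. It takes a Hamiltonian operator $K$ to a Hamiltonian operator of order $\ord K+2\dim\fa$, which we call the \emph{reduction} $K/\fa$.

If $K$ has order $2\Delta-1$, we denote by $\fa_1\subset\fa_2\subset\fa_3\cong\fsl_2$ the algebras with characteristics
\[
\fa_j=\{Aw_1+\Delta A'w\ :\ A\in\C[y],\ \deg A<j\}.
\]
The \emph{Virasoro operator} is $V_\kappa=\kappa\d^3+2w\d+w_1$, where $\kappa\neq0$. A Lie algebra is \emph{quadratic} if it is equipped with a non-degenerate invariant symmetric form $(\cdot,\cdot)$.

\subsection{Organization of the paper}

In Section~\ref{sec:principal} we construct the quadratic Lie algebra of an operator and show that its coisotropic subalgebras give coverings by operators of lower order. In Section~\ref{sec:darboux} we deduce the Darboux theorem. In Section~\ref{sec:reductive} we find all operators with a reductive Lie algebra, by a residue computation on the projective line. Every other operator is a reduction of one of these, which gives the classification in Section~\ref{sec:classification}. Section~\ref{sec:remarks} contains some examples.

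\section{The Lie algebra of a Hamiltonian operator}\label{sec:principal}

\subsection{Scalar systems}

A \emph{system} is a germ of a projective limit of complex manifolds under submersions, with a non-vanishing vector field $\d$ defined up to a factor. Functions and forms come from finite levels, and Lie algebras act on all sufficiently high levels. The field $\d$ acts on forms by the Lie derivative. Let $\cC$ be the module of one-forms that vanish on $\d$.

The system is \emph{scalar} if there is a \emph{generator} $\vp\in\cC$, that is, a form such that the $\vp_k=\d^k\vp$, $k\geq0$, are a basis of $\cC$. A generator is unique up to an invertible factor. The choice of an independent variable $x$ normalizes $\d$ by $\d x=1$. Then $d=\delta+dx\wedge\d$ on $\Lambda^\bullet\cC$, where $\delta$ preserves $\Lambda^\bullet\cC$ and commutes with $\d$. For example, $J(x,u)$ is scalar with generator $\delta u=du-u_1dx$.

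A \emph{covering} of scalar systems, with generators $\psi'$ and $\psi$, is a map that preserves the direction of $\d$ and pulls $\psi$ back to $L\psi'$ for a differential operator $L\neq0$. Its order is $\ord L$. Orders add under composition, and a covering of order zero is an isomorphism. The coverings between jet spaces are the differential substitutions. An operator on a scalar system always refers to a generator and an independent variable, and is transformed by the rule~\eqref{eq:law}.

We give $\vp_{k_1}\wedge\dots\wedge\vp_{k_p}$ the degree $\sum k_j$. The \emph{symbol} of an element of $\Lambda^p\cC$ is obtained from its part of top degree by replacing each such monomial with $\det(\lambda_i^{k_j})$.

\begin{lemma}\label{lem:inj}
A non-zero differential operator is injective on $\Lambda^p\cC$ for $p\geq1$. In particular, $\d F=0$ only for constant functions $F$. The pull-back along a covering is injective on $\Lambda^p\cC/\d\Lambda^p\cC$ for $p\geq2$.
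\end{lemma}

\begin{proof}
The operator $\d$ multiplies symbols by $\sum\lambda_i$, which gives the first claim. Applying it to $\delta F$ gives the second. A non-zero class modulo $\d$ has a representative of minimal degree, whose symbol is not divisible by $\sum\lambda_i$. A covering of order $k$ multiplies this symbol by $(\lambda_1\cdots\lambda_p)^k$ and a non-zero function, so it remains non-divisible.
\end{proof}

In Section~\ref{sec:existence} we need two classical facts about the system $\cE$ of jets of integral curves of a bracket generating distribution of rank two on an $n$-dimensional manifold $M$.
\begin{itemize}
\item[(F1)] The system $\cE$ is scalar. If $x$ is a function on $M$, then the forms $\delta F$, for functions $F$ on $M$, span $\langle\vp_0,\dots,\vp_{n-2}\rangle$. This is the infinitesimal Brunovsk\'y form~\cite{amp95}.
\item[(F2)] If $\cE$ is covered by a jet space, then it is isomorphic to a jet space. This is a theorem of \'E.~Cartan~\cite{c14}.
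\end{itemize}

\subsection{Principal systems}

A \emph{principal system} of order $N$ is a scalar system $\cE$ with an independent variable $x$, a generator $\vp$, a skew-adjoint operator $S$ of order $N$, and an $N$-dimensional Lie algebra $\fg$ of vector fields, such that:
\begin{itemize}
\item[(i)] $\delta(\vp\wedge S\vp)\in\d\Lambda^3\cC$;
\item[(ii)] $\fg$ preserves $x$, $\d$, $\vp$ and the coefficients of $S$;
\item[(iii)] the functions $\xi_a=\vp(a)$, for $a$ in a basis of $\fg$, are a fundamental system of solutions of $S\xi=0$.
\end{itemize}
Intrinsically, $S$ describes the class of $\vp\wedge S\vp\wedge dx$ modulo $\Lambda^3\cC+d\Lambda^2\cC$. Condition (i) says that its differential lies in $\Lambda^4\cC+d\Lambda^3\cC$. Hence (i) and (iii) survive any change of $x$ and $\vp$.

We have $\vp_k(a)=\d^k\xi_a$ and $a(\xi_b)=\xi_{[a,b]}$. Therefore $\fg$ acts freely, and $\cE/\fg$ is a scalar system with generator $S\vp$. We call this system, equipped with the operator $S$, the \emph{base}.

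Define the bidifferential operator $\langle\cdot,\cdot\rangle$ by
\[
\xi S\eta+\eta S\xi=\d\langle\xi,\eta\rangle.
\]
Its matrix in the derivatives of orders $0,\dots,N-1$ is anti-triangular and non-degenerate. The functions $(a,b):=\langle\xi_a,\xi_b\rangle$ are constant by Lemma~\ref{lem:inj}. Applying an element of $\fg$ to them shows that this form is invariant. Thus $\fg$ is a quadratic Lie algebra.

\begin{proposition}\label{prop:principal}
Every Hamiltonian operator $H$ on $J(x,u)$ is the base of a principal system. The quadratic Lie algebra of this system is determined by $H$.
\end{proposition}

\begin{proof}
On $\hcA[dx]$ the operator $d=D_P+dx\,\d$ is a differential, and $du_s=u_{s+1}dx+\d^sH\theta$. Hence $dx,du_0,du_1,\dots$ and $\theta_0,\dots,\theta_{N-1}$ are free generators over $\cA$.

For large $k$, the subalgebra generated by the differential forms in $x,u_0,\dots,u_k$ and by $\theta_0,\dots,\theta_{N-1}$ is closed under $d$. It is the complex of a transitive Lie algebroid with $N$-dimensional isotropy. Such an algebroid is locally the product of the tangent algebroid and a Lie algebra~\cite{dzu05}. Therefore $\hcA[dx]$ is the algebra of invariant forms on $\cE=J(x,u)\times G$, for a local Lie group $G$ of dimension $N$.

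The forms $dx$ and $\vp_k:=\theta_k$ are a coframe on $\cE$. Define $\d$ by $dx(\d)=1$ and $\vp_k(\d)=0$. Then $\d\vp_k=\iota_\d d\vp_k=\vp_{k+1}$, on invariant forms $\delta=D_P$, and $\delta u=H\vp$. Put $S=H$. Condition (i) is the Jacobi identity and (ii) is clear. Condition (iii) holds because $\delta u$ vanishes on the fibres, while $\vp_0,\dots,\vp_{N-1}$ restrict to a coframe on them.

In any principal system with this base we can normalize $\vp$ so that $S=H$ and $H\vp=\delta u$. By Lemma~\ref{lem:inj}, the equation $\delta(H\vp)=0$ determines $\delta\vp$. So the bracket and the form of $\fg$, written in the coordinates $\vp_0,\dots,\vp_{N-1}$ at the base point, depend only on $H$.
\end{proof}

\subsection{Coisotropic subalgebras}

A subalgebra $\fc\subset\fg$ is coisotropic if $\fc^\perp\subset\fc$. In this case $\fc^\perp$ is an ideal of $\fc$.

\begin{proposition}\label{prop:coiso}
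Let $\fc$ be a coisotropic subalgebra. Then $\cE/\fc^\perp$ is a principal system with quadratic Lie algebra $\fc/\fc^\perp$. The projection of bases $\cE/\fc\to\cE/\fg$ is a covering of order $\dim\fc^\perp$ that takes one operator to the other. The normalizer of $\fc$ preserves all these structures.
\end{proposition}

\begin{proof}
Let $L$ be the monic operator whose kernel consists of the $\xi_a$ with $a\in\fc^\perp$. Its coefficients are invariant under the normalizer of $\fc$, and $\vp'=L\vp$ is a generator of $\cE/\fc^\perp$. Division with remainder gives $S=ML$.

For $a\in\fc$ the operator $\langle\xi_a,\cdot\rangle$ vanishes on the kernel of $L$, so it equals $M_aL$ for some $M_a$. From $\xi_aS=\d\circ\langle\xi_a,\cdot\rangle$ we get $\xi_aM=\d\circ M_a$, and hence $M^*\xi_a=0$. Since $\fc^\perp\subset\fc$, it follows that $M^*=-KL$ for some $K$. Thus
\[
S=L^*KL,\qquad K^*=-K,\qquad KL\xi_a=0\quad\text{for }a\in\fc.
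\]
The operator $K$ has order $\dim\fc/\fc^\perp$, and (ii), (iii) hold for $\vp'$ and $K$. Since $\vp\wedge S\vp\equiv\vp'\wedge K\vp'$ modulo the image of $\d$, condition (i) follows from Lemma~\ref{lem:inj}.

The difference $\xi S\eta-(L\xi)K(L\eta)$ is the total derivative of a bidifferential expression in $\xi$ and $KL\eta$. So the scalar products defined by $S$ and $K$ agree on $\fc$. Finally, the generators of the bases are related by $S\vp=L^*(K\vp')$, and $S=L^*KL$ is the rule~\eqref{eq:law}.
\end{proof}

\begin{lemma}\label{lem:core}
Let $\fj$ be a maximal isotropic ideal of $\fg$. Then $\fg_0=\fj^\perp/\fj$ has no non-zero $\fg$-invariant isotropic subspaces, and it is reductive.
\end{lemma}

\begin{proof}
The first claim restates the maximality of $\fj$. It implies that $W\cap W^\perp=0$ for every $\fg$-invariant subspace $W\subset\fg_0$, so $\fg_0$ is a direct sum of irreducible $\fg$-modules. Each of them is an ideal of $\fg_0$ with no non-trivial characteristic ideals, hence is abelian or semisimple.
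\end{proof}

\section{The Darboux theorem}\label{sec:darboux}

Proposition~\ref{prop:coiso} reduces the Darboux problem to order one. The difficulty is that the resulting system is not known in advance to be a jet space. To prove that it is, we use the following form of an argument of Vergne~\cite{v70}.

\begin{lemma}\label{lem:vergne}
Let $g_{ij}=-g_{ji}$, for $i,j\geq1$ and $i+j\leq m$, be numbers such that
\begin{align}
&g_{ij}=g_{i+1,j}+g_{i,j+1} &&\text{for } i+j<m,\label{eq:rec}\\
&g_{ij}g_{i+j,l}+g_{jl}g_{j+l,i}+g_{li}g_{l+i,j}=0 &&\text{for } i+j+l=m.\label{eq:jac}
\end{align}
Suppose that the numbers $g_{i,m-i}$, $2\leq i\leq m-2$, are not all zero. Then $m$ is odd, and these numbers are equal to $(-1)^i\kappa$ for some $\kappa\neq0$.
\end{lemma}

\begin{proof}
Put $[e_i,e_j]=g_{ij}e_{i+j}$ and $De_i=e_{i+1}$, where $e_i=0$ for $i>m$. By~\eqref{eq:rec}, $D$ is a derivation. The Jacobi identity holds in degree $m$ by~\eqref{eq:jac}, and hence in all lower degrees, since there $D$ is injective.

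In the semidirect product with $\C D$ replace $e_1$ by $e_1-g_{12}D$. This preserves the hypotheses and changes only the constants with an index $1$. So we may assume $g_{12}=0$.

Let $s$ be the least value of $i+j$ with $g_{ij}\neq0$. By~\eqref{eq:rec} we have $g_{i,s-i}=(-1)^i\kappa$ with $\kappa\ne0$, and by skew-symmetry $s=2h-1\geq5$. Suppose that $s<m$. Then~\eqref{eq:rec} and $g_{hh}=0$ give $g_{i,s+1-i}=(-1)^i(h-i)\kappa$. So $[e_1,[e_2,e_{s-2}]]\neq0$, although $e_1$ commutes with $e_2$ and $e_{s-2}$. This contradiction shows that $s=m$.
\end{proof}

\begin{lemma}\label{lem:one}
A principal system of order one is isomorphic to $J(q,z)$ with $\vp=\delta z$, $S=\d$ and $\fg=\C\d_z$. Its base is $J(q,p)$, $p=z_1$, with the operator $\d$.
\end{lemma}

\begin{proof}
Rescale $\vp$ so that $S=\d$. Then $\fg$ is spanned by a field $R$ with $\vp_0(R)=1$ and $\vp_k(R)=0$ for $k\geq1$. As $R$ preserves $\vp$, we have $\iota_Rd\vp=0$. Collecting the terms with $\vp_1$, we can write
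\[
d\vp=\sigma\wedge\vp_1+c,\qquad \sigma\in dx+\cC,\qquad c=\frac12\sum_{a,b\geq2}c_{ab}\,\vp_a\wedge\vp_b .
\]
Modulo the image of $\d$ we have $\delta(\vp_0\wedge\vp_1)\equiv2\vp_1\wedge\delta\vp$, so condition (i) says that
\begin{equation}\label{eq:closed}
\vp_1\wedge c\in\d\Lambda^3\cC.
\end{equation}
We claim that $c=0$. Suppose, on the contrary, that $c$ is non-zero of degree $m$. Then $m\geq5$.

Let $\mathcal I$ be the ideal generated by $\sigma$, $\vp_1$ and the products $\vp_a\wedge\vp_b$ with $a+b\leq m$. Since $d^2\vp=0$, we have $dc\in\mathcal I$. Moreover $d\vp_a=\d^a(\sigma\wedge\vp_1)+\d^ac$, and $\d^a(\sigma\wedge\vp_1)\wedge\vp_b\in\mathcal I$ for $a+b\leq m$. Therefore
\begin{equation}\label{eq:ideal}
\sum_{a,b}c_{ab}\,\d^ac\wedge\vp_b\in\mathcal I.
\end{equation}
Let $g_{ij}$ be the value at the base point of the coefficient of $\vp_{m-i}\wedge\vp_{m-j}$ in $\d^{m-i-j}c$. This is a term of top degree, so~\eqref{eq:rec} holds. For distinct $i,j,l\geq1$ with $i+j+l=m$, the monomial $\vp_{m-i}\wedge\vp_{m-j}\wedge\vp_{m-l}$ does not lie in the monomial ideal $\mathcal I$. Its coefficient in~\eqref{eq:ideal} must vanish, which is~\eqref{eq:jac}. For non-distinct indices~\eqref{eq:jac} is trivial.

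By Lemma~\ref{lem:vergne}, $m$ is odd, and the top part of $\vp_1\wedge c$ is a non-zero multiple of $\vp_1\wedge\tilde c$, where
\[
\tilde c=\sum_{a=1}^{m-1}(-1)^a\vp_a\wedge\vp_{m-a},\qquad \d\tilde c=-2\vp_1\wedge\vp_m .
\]
Modulo the image of $\d$ we have $\vp_1\wedge\tilde c\equiv2\vp_0\wedge\vp_1\wedge\vp_m$. By~\eqref{eq:closed}, the symbol of $\vp_0\wedge\vp_1\wedge\vp_m$ must then vanish for $\lambda_1+\lambda_2+\lambda_3=0$. But its value at $(1,2,-3)$ is $2^{m+2}-3^m-5$, which is negative for $m\geq5$. This proves the claim.

Thus $d\vp\wedge d\vp=0$ and $\vp\wedge d\vp\neq0$. By the theorem of Pfaff, $\vp=dz-p\,dq$ for independent functions $q,p,z$. The resulting covering $\cE\to J(q,z)$ has order zero, so it is an isomorphism, and $R=\d_z$. The equality $S=\d$ is not affected by the change of independent variable.
\end{proof}

\begin{theorem}\label{thm:darboux}
Near a generic point, every scalar Hamiltonian operator of order $2n+1$ is the image of the operator $\d$ under a differential substitution of order $n$. More generally, the base of any principal system of order $2n+1$ is the image of $(J(q,p),\d)$ under a covering of order $n$.
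\end{theorem}

\begin{proof}
By Proposition~\ref{prop:principal} it suffices to prove the second statement. Let $\fh\oplus\fn$ be a Borel subalgebra of the reductive algebra $\fg_0$ of Lemma~\ref{lem:core}. Its orthogonal complement is $\fn$, and $\dim\fh$ is odd. Let $\fh'\subset\fh$ be a minimal coisotropic subspace, and let $\fc\subset\fj^\perp$ be the preimage of $\fh'\oplus\fn$. Then $\fc$ is a coisotropic subalgebra with $\dim\fc^\perp=n$. Apply Proposition~\ref{prop:coiso} and Lemma~\ref{lem:one}.
\end{proof}

\section{Main computation}\label{sec:reductive}

In this section we determine the bases of all principal systems with a reductive Lie algebra.

\subsection{The abelian case}

\begin{lemma}\label{lem:abelian}
If $\fg$ is abelian, then $\cE=J(x,w)$ with $\vp=\delta w$ and a field-independent operator $S$. The algebra $\fg$ acts by the shifts $w\mapsto w+\xi(x)$ with $S\xi=0$, and the base is $J(x,u)$ with $u=Sw$.
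\end{lemma}

\begin{proof}
We may assume $N>1$. Let $\fj$ be a maximal isotropic subspace. By Lemma~\ref{lem:one} we have $\cE/\fj=J(q,z)$, and $\fg$ acts on it preserving $dz-p\,dq$. The values of this form on $\fg$ are Poisson commuting functions of $q$ and $p$. We choose the Darboux coordinates so that $q$ is one of them. Then $\fg$ acts by shifts $z\mapsto z+F(q)$. Hence the base is $J(x,u)$, with $x=q$ and $u$ linear in $p$, and its operator $S$ is field-independent.

Now $S\vp=\delta u$ implies $S\delta\vp=0$. So $\delta\vp=0$, and $\vp=\delta w$ for a function $w$. The difference $u-Sw$ depends only on $x$ and can be absorbed in $w$. The covering $\cE\to J(x,w)$ has order zero. Finally, $S\xi_a=0$ implies $\delta\xi_a=0$.
\end{proof}

\subsection{One simple root}

Let $\fg$ be reductive and non-abelian, with a Borel subalgebra $\fb=\fh\oplus\fn$. By Proposition~\ref{prop:coiso} and Lemma~\ref{lem:abelian},
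\[
\cE/\fn=J(x,w),\qquad \cE/\fb=J(x,u),\qquad u=Kw,
\]
where $K$ is field-independent of order $l=\dim\fh$, and $\fh$ is the space of solutions of $K\xi=0$. From now on $x$, $\d$ and $\delta$ refer to these coordinates, which are invariant only under $\fb$. For $\xi\in\fh$ put $\Phi_\xi=\langle\xi,w\rangle$, with the pairing defined by $K$. This function has order $l-1$ in $w$ if $\xi\ne0$. It satisfies $\d\Phi_\xi=\xi u$, and $e^{\Phi_\xi}$ has weight $(\xi,\cdot)$ under $\fh$.

We identify $\fh^*$ with $\fh$. The algebra $\fg$ is generated by $\fb$ and by root vectors $f_\alpha$, whose weights $\alpha$ form a system of simple roots. The opposite root vectors $e_\alpha\in\fn$ are normalized by $[e_\alpha,f_\alpha]=\alpha$. Put $z_\alpha=\delta w(f_\alpha)/\alpha(x)$.

\begin{lemma}\label{lem:root}
We have $l=1$ or $l=3$. If $l=1$, the base is a Virasoro operator. If $l=3$, then $\d z_\alpha=h_\alpha(x)e^{\Phi_\alpha}$ for a function $h_\alpha\neq0$.
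\end{lemma}

\begin{proof}
We drop the index $\alpha$ from $e,f,z,h$. Let $\cE'$ be the quotient of $\cE$ by $(\fb+\C f)^\perp$, and let $\vp$ be a generator of it. Then $\cE'/\C e=J(x,w)$, and $\delta w\in\langle\vp_0,\vp_1\rangle$. The field $f$ preserves this module, so the Lie derivative of $\delta w$ along $f$ satisfies
\begin{equation}\label{eq:lie}
\alpha\,\delta z+f(x)\,\delta w_1\in\langle\vp_0,\vp_1\rangle .
\end{equation}
The function $z$ has weight $\alpha$, and $e(z)=1$. Hence $F=\d z$ is a non-zero function on $J(x,w)$ of the form $he^{\Phi_\alpha}$, where $h$ is a function on $J(x,u)$. Applying $\d$ to~\eqref{eq:lie}, we find that $F$ has order at most $2$ in $w$ and that $f(x)=-\alpha F_{w_2}$. Thus, on functions on $J(x,w)$,
\begin{equation}\label{eq:f}
f=D_{\alpha z}-\alpha F_{w_2}\,\d .
\end{equation}
If $l\geq3$, the bound on the order shows first that $h$ depends only on $x$, and then that $l=3$.

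Let $l=1$. We may take $K=\d$, so that $\alpha$ is constant and $\Phi_\alpha=\alpha w$. Normalize $\vp$ by $\vp(e)=1$. Then $\d\vp=\mu\,\delta w$ with $\mu\neq0$, and $S=L^*\d L$ with $L=\mu^{-1}\d$. The equation $S\vp(f)=0$ gives $\mu=\kappa F$ for a constant $\kappa$.

On the other hand, $\delta z-\vp$ is a form on $J(x,w)$, and its total derivative is $\delta F-\mu\,\delta w$. So $\mu$ is the variational derivative of $F$:
\[
\mu=\alpha F-\d G,\qquad G=F_{w_1}-\d F_{w_2}.
\]
Thus $(\alpha-\kappa)F=\d G$. Since $\mu\neq0$, the function $F$ is not a total derivative on $J(x,w)$, and so $\d G=0$. As $G$ has non-zero weight, $G=0$.

This equation means that $F=e^{\alpha w}(A+Bu_1)$, where $A,B$ are functions of $x,u$ with $A_u-B_x=\alpha uB$. Write $A\,dx+B\,du=e^{\alpha g}dy$ with functions $g,y$ of $x,u$. The last equation becomes $(dg+u\,dx)\wedge dy=0$, that is, $dg+u\,dx=v\,dy$ for a function $v$. The contact transformation $(x,w,u)\mapsto(y,w+g,v)$ preserves the form $\delta w$, and in the new coordinates $F=e^{\alpha w}$.

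By~\eqref{eq:f}, the field $f$ now annihilates $y$ and $T=v_1-\frac\alpha2v^2$. The coverings $J(y,v)\to\cE/\fg$ and $J(y,v)\to J(y,T)$ both have order one, so $\cE/\fg=J(y,T)$. Its operator is
\[
-(\d-\alpha v)\,\d\,(\d+\alpha v)=-(\d^3+2\alpha T\d+\alpha T_1),
\]
which is a Virasoro operator after a rescaling of $T$.
\end{proof}

In the rest of the computation $l=3$. After a linear change of variables $K=\d^3$. Then $\fh$ is the space of polynomials of degree at most two, and $(\xi,\eta)=\xi\eta''-\xi'\eta'+\xi''\eta$. Put
\[
r_\alpha=\alpha^2h_\alpha,\qquad s_\alpha=\alpha h_\alpha''+3\alpha'h_\alpha'+3\alpha''h_\alpha .
\]
Formula~\eqref{eq:f} gives
\begin{equation}\label{eq:action}
\begin{gathered}
f_\alpha(x)=-r_\alpha e^{\Phi_\alpha},\qquad f_\alpha(u)=(\alpha r_\alpha u^2+2r_\alpha'u+s_\alpha)e^{\Phi_\alpha},\\
f_\alpha(\Phi_\xi)=(\xi,\alpha)z_\alpha+\frac{\xi r_\alpha'-\xi'r_\alpha}{\alpha}\,e^{\Phi_\alpha}.
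\end{gathered}
\end{equation}

The normalization $K=\d^3$ is preserved by $w\mapsto-w$ and by the M\"obius transformations of $x$, under which $w$ and the elements of $\fh$ behave as vector fields on $\mathbb P^1$. Together they induce the full orthogonal group of $\fh$. It is also preserved by the shifts $w\mapsto w+g(x)$. A shift adds one and the same arbitrary term to all the quadratic differentials
\[
\omega_\alpha=\frac1\alpha\,\big(\log(\alpha h_\alpha)\big)'\,dx^2 .
\]
The direction of $f_\alpha$ on $J(x,u)$ depends only on $\alpha$ and $\omega_\alpha$, and the functions on the base are the common invariants of the $f_\alpha$ on $J(x,u)$. Hence \emph{the base is determined by the simple roots and the differences $\omega_{\alpha\beta}=\omega_\beta-\omega_\alpha$}, up to the choice of a base point in $J(x,u)$.

\subsection{Two simple roots}

Let $\alpha\neq\beta$ be simple roots. Put $\alpha^\vee=2\alpha/(\alpha,\alpha)$, $k=-(\beta,\alpha^\vee)$ and $k'=-(\alpha,\beta^\vee)$. Evaluation at a point $P$ is the pairing with an isotropic vector, since $\xi(P)=(\xi,\frac12(x-P)^2)$. The roots are not isotropic, and they span a non-degenerate plane. So $\alpha$ and $\beta$ have four distinct zeros on $\mathbb P^1$.

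\begin{lemma}\label{lem:poles}
The differential $\omega=\omega_{\alpha\beta}$ is rational, and its poles are as follows.
\begin{enumerate}
\item At a zero of $\alpha$, in a projective coordinate $t$ with $\alpha=ct\d_t$, we have $\omega=(c^{-1}t^{-2}+O(1))\,dt^2$. At the zeros of $\beta$ the analogous formula holds for $-\omega$.
\item Every other pole $P$ is simple, and $m_P=\Res_P\beta\omega$ and $m'_P=-\Res_P\alpha\omega$ are positive integers.
\end{enumerate}
\end{lemma}

\begin{proof}
The statement is not affected if we multiply $S$ by a constant, which rescales the roots and the $\omega_\alpha$ by inverse factors. So we may assume that $\alpha=-2x$, with either zero of $\alpha$ at the origin. After a shift we have $r_\alpha=1$, $s_\alpha=0$ and $\omega_\alpha=dx^2/(2x^2)$. Also $\beta=a+kx+bx^2$ for some constants $a,b$.

Put $\Psi=e^{\Phi_x}$ and $\zeta=f_\alpha(\Phi_x)$. By~\eqref{eq:action}, the field $f_\alpha$ annihilates
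\[
\Phi_1,\qquad \tau=\Phi_{x^2}+x,\qquad T=x^2+u^{-1},
\]
and $f_\alpha(x)=u^{-1}\d\zeta=-\Psi^{-2}$. Since $f_\alpha(\Phi_1)=0$, the field $f_\alpha$ commutes with $u^{-1}\d$. Hence $f_\alpha(\zeta)+\zeta^2$ is constant, and it vanishes because its weight is $2\alpha$. The flow of $f_\alpha$ is therefore
\begin{equation}\label{eq:flow}
\Psi\mapsto(1+t\zeta)\Psi,\qquad x\mapsto x-\frac{t\Psi^{-2}}{1+t\zeta}.
\end{equation}

Write $r=r_\beta$ and $s=s_\beta$. By~\eqref{eq:action} we have $f_\beta(T)=-e^{a\Phi_1+b\tau}\Psi^k\,R(x,T)$, where
\[
R=e^{-bx}\big[(2x+\beta)r+2r'(T-x^2)+s\,(T-x^2)^2\big].
\]
The Serre relation $(\ad f_\alpha)^{k+1}f_\beta=0$ gives $f_\alpha^{k+1}f_\beta(T)=0$. By~\eqref{eq:flow}, this means that $R$ is a polynomial in $x$ of degree at most $k$. The coefficients of $T^2$, $T$ and $1$ show successively that $e^{-bx}s$, $e^{-bx}r'$ and $e^{-bx}(2x+\beta)r$ are polynomials. So $r$ and $s$ are entire, and $e^{-bx}r$ is rational. Thus
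\[
\omega=\Big(\frac{r'}{\beta r}-\frac{\beta'}{\beta^2}-\frac1{2x^2}\Big)dx^2
\]
is rational. Away from the zeros of $\alpha$ and $\beta$ its poles are simple, and $m_P=\ord_Pr$. Exchanging $\alpha$ and $\beta$ completes the proof of (2).

The same formula gives the leading term in (1) at the zeros of $\alpha$, and hence, by symmetry, at the zeros of $\beta$. Comparing with the formula once more, we see that $r$ does not vanish at a zero of $\beta$. So $h_\beta\,dx$ has a double pole there. Its residue is zero, since otherwise $s$ would have a double pole. In a coordinate with $\beta=ct\d_t$ we get that $h_\beta$ is proportional to $t^{-2}+O(1)$, so $\omega_\beta=(-c^{-1}t^{-2}+O(1))dt^2$, while $\omega_\alpha$ is regular. This proves (1) for $\beta$, and by symmetry for $\alpha$.
\end{proof}

For a simple pole $P$ define $\nu_P\in\fh$ by $(\xi,\nu_P)=\Res_P\xi\omega$. This vector is isotropic and determines $P$. A rational quadratic differential on $\mathbb P^1$ is determined by its polar parts, so $\omega$ is determined by $\alpha$, $\beta$ and the $\nu_P$.

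\begin{lemma}\label{lem:two}
We have $\sum_P\nu_P=\beta^\vee-\alpha^\vee$, and one of the following holds:
\begin{itemize}
\item[(a)] there are two simple poles, with $(m_P,m_P')$ equal to $(1,k'+1)$ and $(k+1,1)$;
\item[(b)] there is one simple pole, with $(m_P,m_P')=(2,2)$, and $(\alpha,\beta)=(\alpha,\alpha)+(\beta,\beta)=0$.
\end{itemize}
In both cases $\omega$ is determined by $\alpha$ and $\beta$, up to the reflection of $\fh$ that fixes them.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:poles}, the residue of $\xi\omega$ is $\frac12(\xi,\alpha^\vee)$ at each zero of $\alpha$, and $-\frac12(\xi,\beta^\vee)$ at each zero of $\beta$. The residue theorem gives the first claim. Pairing it with $\beta$ and $\alpha$ we obtain
\[
\sum m_P=k+2,\qquad \sum m'_P=k'+2 .
\]
If $k=k'=0$, this leaves two poles of type $(1,1)$ or one pole of type $(2,2)$. In the latter case $\beta^\vee-\alpha^\vee$ is isotropic, which gives (b).

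Otherwise we may assume $k=1$ and $k'\in\{1,2,3\}$. The squared length of the projection of $\nu_P$ to the plane $\langle\alpha,\beta\rangle$ is a fixed non-zero multiple of $Q(m_P,m_P')$, where
\[
Q(m,m')=k'm^2-k'mm'+m'^2>0 .
\]
The $\nu_P$ are isotropic, and their components orthogonal to this plane add up to zero. Hence $\sum\pm\sqrt{Q(m_P,m_P')}=0$ for some signs. This excludes a single pole. For three poles all $m_P$ equal $1$, and the values of $Q$ are $(1,1,1)$, $(1,1,2)$ or $(1,1,3)$, which is also impossible. For two poles we get $Q(1,j)=Q(2,k'+2-j)$. This reads $(4-k')(j-k'-1)=0$ and gives (a).

Let $\nu=\nu_P$ for the pole of type $(1,k'+1)$ in case (a), and let $\nu=\nu_P/2$ in case (b). Then $\rho=\beta^\vee-\nu$ satisfies
\begin{equation}\label{eq:rho}
(\rho,\rho)=0,\qquad(\rho,\alpha)=(\rho,\beta)=1 .
\end{equation}
These equations determine $\rho$ up to the reflection, and $\rho$ determines all the $\nu_P$.
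\end{proof}

\subsection{Three simple roots}

Let $\fs$ denote a semisimple Lie algebra of rank two, that is, one of type $A_1\times A_1$, $A_2$, $B_2$ or $G_2$. We call the following quadratic Lie algebras \emph{admissible}:
\begin{itemize}
\item[(I)] $\fs\oplus\C$, with any non-degenerate invariant form;
\item[(II)] $\fs\oplus\fsl_2$, with a form that vanishes on the principal $\fsl_2$-subalgebra;
\item[(III)] $\fsl_3\oplus\fsl_2$, with a multiple of the difference of the trace forms of the defining representations.
\end{itemize}

\begin{proposition}\label{prop:unique}
If the Lie algebra $\fg$ of a principal system is reductive with at least two simple roots, then it is admissible. The base is determined by $\fg$, up to the choice of a base point in $J(x,u)$.
\end{proposition}

\begin{proof}
For two simple roots this follows from Lemmas~\ref{lem:root} and~\ref{lem:two}. Let there be three, $\alpha_1,\alpha_2,\alpha_3$. Then $\omega_{12}+\omega_{23}+\omega_{31}=0$. By Lemma~\ref{lem:poles}(1), $\omega_{12}$ is regular at the zeros of $\alpha_3$, and similarly for the other pairs.

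At a simple pole of $\omega_{ij}$ the ratio $\alpha_i/\alpha_j=-m'_P/m_P$ is negative. The product of the three cyclic ratios is $1$, so no point is a simple pole of all three differentials. Hence each simple pole belongs to exactly two of them, say to the two $\omega_{ji}$ with $j\neq i$. We give it the label $i$. These two differentials have the same residue vector $\nu$ at this pole, and we call $(\alpha_i,\nu)$ its multiplicity.

Let $N_i$ be the number of poles with label $i$. By Lemma~\ref{lem:two} we have $N_i+N_j\in\{1,2\}$. So, up to order, $(N_1,N_2,N_3)$ is $(1,1,1)$ or $(1,1,0)$. Denote the residue vectors by $\nu_i$ and the multiplicities by $n_i$.

In the first case all pairs are of type (a), so $n_i=1$ if and only if $n_j=1$. Two of the three roots are orthogonal, and for them the multiplicities are $1$. Hence all $n_i$ equal $1$. Since $\nu_j-\nu_i=\alpha_j^\vee-\alpha_i^\vee$, the vector $\rho=\alpha_i^\vee-\nu_i$ does not depend on $i$. It is isotropic, and $(\rho,\alpha_i)=1$ for all $i$. So $\rho$ spans the Cartan subalgebra of a principal $\fsl_2$, and the $\nu_i$ are determined by the roots. In a simple Lie algebra $(\rho,\rho)\neq0$. Thus $\fg$ is of type (II).

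In the second case the pairs $(1,3)$ and $(2,3)$ are of type (b). So $\alpha_3$ is orthogonal to $\alpha_1$ and $\alpha_2$, and $(\alpha_1,\alpha_1)=(\alpha_2,\alpha_2)=-(\alpha_3,\alpha_3)$. Moreover $\nu_i=\alpha_i^\vee-\alpha_3^\vee$ and $n_1=n_2=2$. The pair $(1,2)$ is of type (a), which forces $k=k'=1$. Thus $\fg$ is of type (III).
\end{proof}

\subsection{Existence}\label{sec:existence}

We now show that all admissible algebras occur. We restrict the symplectic form of the chiral Wess--Zumino--Witten model to curves in a homogeneous space.

\begin{lemma}\label{lem:exist}
Let $\fg$ be a quadratic Lie algebra of dimension $N=2n-5$. Let $\fd$ be an isotropic subspace of dimension $n-3$ that generates $\fg$. Let $\fk\subset\fd$ be a subalgebra of codimension two in $\fd$ with $[\fk,\fd]\subset\fd$. Then $\fg$ is the Lie algebra of a principal system.
\end{lemma}

\begin{proof}
Let $G$ be a Lie group of $\fg$, and let $M$ be its local homogeneous space with isotropy $\fk$. It has dimension $n$ and carries the invariant bracket generating distribution $\fd/\fk$. Let $\cE$ be the scalar system given by (F1), with $x$ a function on $M$. Choose a local section $g\colon M\to G$ and put
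\[
A=g^{-1}\d g,\qquad \nabla=\d+\ad A,\qquad g^{-1}\delta g=\Theta\vp .
\]
Here $\Theta$ is a $\fg$-valued differential operator of order at most $n-2$. The function $A$ takes values in $\fd$, and $\nabla\Theta\vp=\delta A$. So the coefficients of $\nabla\Theta$ lie in $\fd$.

Put $S=\Theta^*\nabla\Theta$. This operator is skew-adjoint. The leading coefficient of $\Theta$ lies in the isotropic space $\fd$, so $\ord S<2n-3$, and hence $\ord S\leq N$. With $\mu=\delta g\,g^{-1}$ we have $\vp\wedge S\vp\equiv(\mu,\d\mu)$ modulo the image of $\d$. By the Maurer--Cartan equation $\delta(\mu,\d\mu)=-\frac16\d([\mu,\mu],\mu)$, which proves (i).

The algebra $\fg$ acts on $\cE$. For $a\in\fg$ we have $\Theta\xi_a=\Ad_g^{-1}a+\chi_a$, where $\chi_a\in\fk+\C A\subset\fd$ and $\nabla\Ad_g^{-1}a=0$. Since $\fd$ is isotropic, for every $\xi$ we get
\[
(\Theta\xi,\nabla\Theta\xi_a)=(\Theta\xi,\nabla\chi_a)=\d(\Theta\xi,\chi_a).
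\]
Write $(\Theta\xi,\nabla\Theta\eta)=\xi S\eta+\d\gamma(\xi,\eta)$ with a bidifferential operator $\gamma$. Then $S\xi_a=0$ and $\gamma(\xi,\xi_a)=(\Theta\xi,\chi_a)$. Consequently
\[
\langle\xi_a,\xi_b\rangle=(\Theta\xi_a,\Theta\xi_b)-(\Theta\xi_a,\chi_b)-(\Theta\xi_b,\chi_a)=(a,b).
\]
So $S\neq0$, and the map $a\mapsto\xi_a$ is injective. Thus $S$ has order $N$, condition (iii) holds, and the scalar product is the given one.

Since $S\xi_a=0$, Cartan's formula and (i) show that $\fg$ preserves the class of $\vp\wedge S\vp\wedge dx$. Replace $x$ by a $\fg$-invariant function and rescale $\vp$ so that $S$ is monic. This determines $\vp$ up to sign, so (ii) holds.
\end{proof}

\begin{proposition}\label{prop:exist}
Every admissible $\fg$ is the quadratic Lie algebra of a Hamiltonian operator.
\end{proposition}

\begin{proof}
For type (II) let $\langle e,\rho,f\rangle$ be the principal $\fsl_2$, with $e\in\fn$, $\rho\in\fh$ and $f=\sum f_\alpha$. Put
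\[
\fk=\C\rho+\C e+[\fn,\fn],\qquad \fd=\C f+\C\rho+(\fn\cap f^\perp).
\]
Since $(\rho,\rho)=(e,f)=0$, the space $\fd$ is isotropic and contains $\fk$. Also $[\fk,\fd]\subset\fd$, and the dimensions are $\dim\fn\mp1$, as required. The subalgebra generated by $\fd$ contains $\fh\cap\rho^\perp$, which lies in $[f,\fn\cap f^\perp]$. On this plane the three simple roots are distinct, because $\rho$ is not proportional to a difference of two of them. So the subalgebra contains every $f_\alpha$. Together with $e$ they generate $\fg$.

For type (III) embed $\fsl_2$ in the upper left corner of $\fsl_3$, and let $\fk\subset\fsl_3\oplus\fsl_2$ be the diagonal copy of $\fsl_2$. Put
\[
\fd=\fk+\left\{\begin{pmatrix}0&0&v_1\\0&0&v_2\\-v_2&v_1&0\end{pmatrix}\right\}.
\]
This space is isotropic and $\fk$-invariant. The commutator of two independent matrices of this form is a non-zero multiple of $\mathrm{diag}(1,1,-2)$, so they generate $\fsl_3$, and $\fd$ generates $\fg$.

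In both cases Lemma~\ref{lem:exist} gives a principal system. The algebras of type (I) are Levi factors of parabolic subalgebras in these, so Proposition~\ref{prop:coiso} applies. Indeed, the form on $\fs$ extends to a form of type (II) unless it vanishes on the principal $\fsl_2$ of $\fs$. That happens only for $\fsl_2\oplus\fsl_2$ with opposite forms, which occurs in type (III).

Each base obtained in this way is the system of integral curves of a rank two distribution on a quotient of a high prolongation of $M$. By Theorem~\ref{thm:darboux} it is the image of $(J(q,p),\d)$. So it is a jet space by (F2), and its operator is Hamiltonian.
\end{proof}

We denote this operator by $H(\fg)$. By Proposition~\ref{prop:unique} it is the image of $\d^3$ under the quotient of $J(x,u)$ by the directions $f_\alpha$, taken near any generic point.

\section{The classification}\label{sec:classification}

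It remains to find the reductions of the operators obtained so far. We call a symmetry of a monic field-independent operator of order $2\Delta-1$ \emph{affine} if its characteristic is $A(y)w_1+\Delta A'(y)w+g(y)$.

\begin{lemma}\label{lem:sym}
The symmetries of $\d$ have characteristics $\d F(y,w)$, so they are the Hamiltonian vector fields on the $(y,w)$-plane. The symmetries of a monic field-independent operator of order $M\geq3$ are affine. The symmetries of $V_\kappa$ have characteristics $V_\kappa A(y)$, so they are the infinitesimal changes of the coordinate $y$.
\end{lemma}

\begin{proof}
Write $\ell_Q=A\d+B$, and let $M=2\Delta-1$ be the order of the operator. The coefficient of $\d^M$ in~\eqref{eq:sym} gives $B=\Delta\,\d A$. For $M=1$ this says that the variational derivative of $Q$ vanishes.

For a field-independent operator with $M\geq3$, the coefficient of $\d^{M-2}$ is a field-independent linear equation $\frac12\binom{M+1}{3}\d^3A+\dots=0$. So $\delta A=0$ by Lemma~\ref{lem:inj}. For $V_\kappa$ the coefficient of $\d$ gives $Q=V_\kappa A$. Since $Q$ has order at most one, $A$ depends only on $y$.
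\end{proof}

\begin{lemma}\label{lem:affine}
Let $\fa$ be a finite-dimensional algebra of affine symmetries of a monic field-independent operator $K$. If $K=\d$, assume that $\fa\not\cong\fsl_2$. Then $K/\fa$ is equivalent to a field-independent operator, to $K'/\fa_1$ where $K'$ has constant coefficients, to $\d^M/\fa_2$, or to $\d^M/\fa_3$.
\end{lemma}

\begin{proof}
The elements with $A=0$ form an ideal. The reduction by this ideal is a linear substitution and gives a field-independent operator. By Lemma~\ref{lem:sym} we may therefore assume that the ideal is zero.

Then $\fa$ is an algebra of vector fields $A\d_y$ on the line. By Lie's classification~\cite{o95}, in a suitable coordinate it consists of the polynomials $A$ of degree less than $j$, where $j\leq3$. Rescale $w$ so that $K$ is monic again. The free terms $g_A$ form a cocycle for the action $g\mapsto Ag'+\Delta A'g$, and a shift of $w$ changes it by a coboundary.

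A shift makes $g_1=0$. Then $g_y$ is constant, and a constant shift makes it zero. Finally $g_{y^2}$ is a constant with $(\Delta-1)g_{y^2}=0$, so it vanishes by our assumption. Thus $\fa=\fa_j$. Invariance under $\fa_1$ means that $K$ has constant coefficients, and invariance under $\fa_2$ means that $K=\d^M$.
\end{proof}

\begin{lemma}\label{lem:plane}
Let $\fa$ be a finite-dimensional algebra of symmetries of $\d$. In suitable Darboux coordinates, one of the following holds: $\fa\not\cong\fsl_2$ and $\fa$ consists of affine symmetries; $\fa$ is the equiaffine algebra $\fsl_2\ltimes\C^2$; or $\fa\cong\fsl_2$ has the Hamiltonians $w$, $yw$, $y^2w+\kappa y$ for a constant $\kappa$.
\end{lemma}

\begin{proof}
Suppose that $\fa$ is not semisimple, and let $\fm$ be a minimal non-zero abelian ideal. The Poisson brackets of its Hamiltonians are constant. If they all vanish, take one of these Hamiltonians as $y$. Then they all depend only on $y$. For any Hamiltonian $F$ of $\fa$ it follows that $F_w$ depends only on $y$, so $\fa$ is affine. Otherwise we take two of them as $y$ and $w$. Then $\fm$ is the algebra of translations and $\fa\subset\fsl_2\ltimes\C^2$, with equality because $\fm$ is irreducible.

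Let $\fa\neq0$ be semisimple. By the above, its Borel subalgebra is affine. The elements with $A=0$ form an abelian ideal of the Borel subalgebra, which meets the Cartan subalgebra trivially. So the latter consists of commuting vector fields on the line, and $\fa\cong\fsl_2$.

The moment map is a Poisson map to $\fsl_2^*$. The pull-back of the Casimir function commutes with two independent functions, so it is constant. Hence the moment map identifies the plane locally with a coadjoint orbit. The moment maps $(w,\,yw+\kappa/2,\,y^2w+\kappa y)$ realize all values of the Casimir function.
\end{proof}

\begin{theorem}\label{thm:main}
Near a generic point, every scalar Hamiltonian operator of order $N$ is equivalent to a member of one of the four series
\begin{itemize}
\item[(S0)] a field-independent skew-adjoint operator;
\item[(S1)] $K/\fa_1$, where $K$ is skew-adjoint of order $N-2$ with constant coefficients;
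\item[(S2)] $\d^{N-4}/\fa_2$;
\item[(S3)] $\d^{N-6}/\fa_3$;
\end{itemize}
or to one of the exceptional operators
\begin{itemize}
\item[(E1)] $V_\kappa$, $V_\kappa/\fa_1$, $V_\kappa/\fa_2$, $V_\kappa/\fa_3$, with $N=3,5,7,9$;
\item[(E2)] $\d/\fa$, where $\fa$ has the Hamiltonians $w$, $yw$, $y^2w+\kappa y$ with $\kappa\neq0$, or is the equiaffine algebra, with $N=7,11$;
\item[(E3)] $H(\fg)$ for $\fg$ of type {\rm(I)}, with $N=7,9,11,15$;
\item[(E4)] $H(\fg)$ for $\fg$ of type {\rm(II)}, with $N=9,11,13,17$;
\item[(E5)] $H(\fg)$ for $\fg$ of type {\rm(III)}, with $N=11$.
\end{itemize}
All these operators are Hamiltonian. The operators $H(\fg)$ with non-isomorphic quadratic Lie algebras are not equivalent to each other, nor to any other operator in the list. In particular, the four series exhaust the orders $N>17$, and this bound is sharp.
\end{theorem}

\begin{proof}
Let $\cE$ be the principal system of $H$, and let $\fj$ and $\fg_0$ be as in Lemma~\ref{lem:core}. By Proposition~\ref{prop:coiso}, $\cE_0=\cE/\fj$ is a principal system with the reductive Lie algebra $\fg_0$. The algebra $\fa=\fg/\fj^\perp$ acts freely on its base and preserves its operator $K$, and $H=K/\fa$.

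If $\fg_0$ is abelian, then $K$ is field-independent by Lemma~\ref{lem:abelian}. Lemmas~\ref{lem:sym}, \ref{lem:affine} and~\ref{lem:plane} give (S0)--(S3) or (E2). Otherwise $\fg_0$ has rank $1$ or $3$, by Lemma~\ref{lem:root}.

In rank one $K=V_\kappa$. This operator keeps its form under all changes of $y$, with $w$ transforming as a multiple of a projective connection. Lemma~\ref{lem:sym} and Lie's classification on the line then give (E1).

Let the rank be three. The centre of $\fg_0$ cannot have dimension two, since its two isotropic lines would be $\fg$-invariant. So $K=H(\fg_0)$ by Proposition~\ref{prop:unique}, and we have to show that $\fa=0$.

An element $a\in\fg/\fj$ acts on $\fg_0$ by a skew derivation. This derivation is inner, because the centre has dimension at most one. Subtracting an element of $\fg_0$, we may assume that $a$ commutes with $\fg_0$. Then $a$ induces a contact vector field on $\cE_0/\fn=J(x,w)$ that commutes with the shifts by $1$, $x$ and $x^2$. Its characteristic is therefore a function $g(x)$. Since $a$ commutes with $f_\alpha$, it preserves $z_\alpha$ and $\d z_\alpha=h_\alpha e^{\Phi_\alpha}$. Hence $\langle\alpha,g\rangle=0$, and so $g'''=0$. Thus $a$ acts trivially on $J(x,u)$ and on the base of $\cE_0$. This shows that $\fa=0$.

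Reductions of Hamiltonian operators are Hamiltonian, and so is $H(\fg)$ by Proposition~\ref{prop:exist}. It remains to prove the statement on equivalence. The quadratic Lie algebra is an invariant by Proposition~\ref{prop:principal}, and it is abelian for (S0).

Let $H=K/\fa$ with $\fa\neq0$. Use the invariant $x$ as the independent variable for $K$, and choose the generator that makes $K$ monic. Then $H=LKL^*$, where $L$ and $K$ have coefficients on $J(x,u)$. The map $a\mapsto L^*\xi_a$ sends $\fg$ to the solutions of the operator $LK$, whose order is less than $N$. Its kernel is therefore non-zero, and it is an isotropic ideal. An admissible algebra has no such ideals.
\end{proof}

\section{Some remarks}\label{sec:remarks}

Theorem~\ref{thm:main} is a statement over $\C$ and at generic points; real forms and singular points are not treated. Outside (E3)--(E5) we have not removed repetitions from the list. For instance, $\d/\fa_1$ is field-independent. We have also not compared the normal forms for $N\leq13$ term by term with the formulas of~\cite{dkw10}. The theorem describes each bracket of a scalar Poisson pencil of finite order, but it does not classify the compatible pairs.

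\subsubsection*{KdV and Camassa--Holm}
The second KdV bracket is a Virasoro operator. Its Lie algebra is $\fsl_2$, and the substitution of Theorem~\ref{thm:darboux} is the Miura map, as in~\cite{w88}. The first Camassa--Holm bracket $\d-\frac{\epsilon^2}{8}\d^3$ has the same order but an abelian Lie algebra. So these two operators are not equivalent, although a formal Miura transformation reduces each of them to $\d$.

\subsubsection*{The four series}
For $\fa_1$ the basic invariants are $x=w$ and $u=1/w_1$, and~\eqref{eq:law} gives
\[
K(\d)/\fa_1=-\d\circ u\,K(u^{-1}\d)\circ\d .
\]
These are the linear combinations of the operators $\d^2(u^{-1}\d)^{2j}\d$ of~\cite{dkw10}, and the substitution is the one found in~\cite{v11}. For the other two series put $ds=w^{1/\Delta}dy$. Then one can take $x=y_{ss}/y_s$ for $\fa_2$, the Schwarzian derivative $x=\{y,s\}$ for $\fa_3$, and $u=ds/dx$ in both cases.

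\subsubsection*{Classical $W$-algebras}
The following interpretation was not used in the proofs. In types (I) and (II) choose the coordinate $x$ so that the isotropic vector $\rho$ of~\eqref{eq:rho} is the polynomial $1$. Then one can take $h_\alpha=\alpha'/\alpha^2$. Put $ds=u\,dx$, and let $y$ be an auxiliary parameter along the curves, fixed by the $f_\alpha$. By~\eqref{eq:action}, the currents $J_\xi=\d_y(\Phi_\xi+\xi''\log s_y)$ satisfy
\[
f_\alpha(J_\xi)=(\xi,\alpha)\exp\int J_\alpha\,dy .
\]
These are the screening fields whose common kernel is the classical $W$-algebra of $\fg$, see~\cite{ff96}. The equation $(\rho,\rho)=0$ says that its central charge vanishes. One can thus view $H(\fg)$ as the reduction of this $W$-algebra by the Virasoro constraint, which removes two of its three fields. The operators of orders $15$ and $17$ arise in this way from the $W$-algebra of $G_2$, coupled to a free field and to a Virasoro field, respectively.

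\begin{thebibliography}{99}

\bibitem{amp95} E.~Aranda-Bricaire, C.~H.~Moog, J.-B.~Pomet, \emph{A linear algebraic framework for dynamic feedback linearization}, IEEE Trans. Automat. Control 40 (1995), 127--132.

\bibitem{av86} A.~M.~Astashov, A.~M.~Vinogradov, \emph{On the structure of Hamiltonian operators in field theory}, J. Geom. Phys. 3 (1986), 263--287.

\bibitem{cps16} G.~Carlet, H.~Posthuma, S.~Shadrin, \emph{The bi-Hamiltonian cohomology of a scalar Poisson pencil}, Bull. Lond. Math. Soc. 48 (2016), 617--627; arXiv:1505.03894.

\bibitem{c14} \'E.~Cartan, \emph{Sur l'\'equivalence absolue de certains syst\`emes d'\'equations diff\'erentielles et sur certaines familles de courbes}, Bull. Soc. Math. France 42 (1914), 12--48.

\bibitem{c91} D.~B.~Cooke, \emph{Classification results and the Darboux theorem for low-order Hamiltonian operators}, J. Math. Phys. 32 (1991), 109--119.

\bibitem{dms05} L.~Degiovanni, F.~Magri, V.~Sciacca, \emph{On deformation of Poisson manifolds of hydrodynamic type}, Comm. Math. Phys. 253 (2005), 1--24.

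\bibitem{dkw10} A.~De Sole, V.~G.~Kac, M.~Wakimoto, \emph{On classification of Poisson vertex algebras}, Transform. Groups 15 (2010), 883--907.

\bibitem{dz01} B.~Dubrovin, Y.~Zhang, \emph{Normal forms of hierarchies of integrable PDEs, Frobenius manifolds and Gromov--Witten invariants}, arXiv:math/0108160.

\bibitem{dzu05} J.-P.~Dufour, N.~T.~Zung, \emph{Poisson structures and their normal forms}, Progr. Math. 242, Birkh\"auser, 2005, Chapter~8.

\bibitem{ff96} B.~Feigin, E.~Frenkel, \emph{Integrals of motion and quantum groups}, Lecture Notes in Math. 1620, Springer, 1996, 349--418.

\bibitem{gd79} I.~M.~Gelfand, I.~Ya.~Dorfman, \emph{Hamiltonian operators and algebraic structures related to them}, Funct. Anal. Appl. 13 (1979), 248--262; \emph{Hamiltonian operators and infinite-dimensional Lie algebras}, ibid. 15 (1981), 173--187.

\bibitem{g02} E.~Getzler, \emph{A Darboux theorem for Hamiltonian operators in the formal calculus of variations}, Duke Math. J. 111 (2002), 535--560.

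\bibitem{lz13} S.-Q.~Liu, Y.~Zhang, \emph{Bihamiltonian cohomologies and integrable hierarchies I: a special case}, Comm. Math. Phys. 324 (2013), 897--935.

\bibitem{mr85} A.~Medina, Ph.~Revoy, \emph{Alg\`ebres de Lie et produit scalaire invariant}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 553--561.

\bibitem{m87} O.~I.~Mokhov, \emph{Hamiltonian differential operators and contact geometry}, Funct. Anal. Appl. 21 (1987), 217--223.

\bibitem{o88} P.~J.~Olver, \emph{Darboux' theorem for Hamiltonian differential operators}, J. Differential Equations 71 (1988), 10--33.

\bibitem{o95} P.~J.~Olver, \emph{Equivalence, invariants, and symmetry}, Cambridge University Press, 1995.

\bibitem{v70} M.~Vergne, \emph{Cohomologie des alg\`ebres de Lie nilpotentes. Application \`a l'\'etude de la vari\'et\'e des alg\`ebres de Lie nilpotentes}, Bull. Soc. Math. France 98 (1970), 81--116.

\bibitem{v11} J.~Vodov\'a, \emph{The Darboux coordinates for a new family of Hamiltonian operators and linearization of associated evolution equations}, Nonlinearity 24 (2011), 2569--2574.

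\bibitem{w88} G.~Wilson, \emph{On the quasi-Hamiltonian formalism of the KdV equation}, Phys. Lett. A 132 (1988), 445--450.

\end{thebibliography}

\end{document}
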